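\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\var}{\mathsf{var}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\ISO}{\mathsf{ISO}(\mathcal{G},\mathcal{H})}
\newcommand{\Elim}{\mathsf{Elim}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}

\title{Pool Resolution Simulates Resolution\\ for Bounded Width and for Graph Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much of the power of resolution remains available to clause learning when restarts are forbidden. The standard proof systems for this setting are Van Gelder's pool resolution and the system regWRTI of Buss, Hoffmann, and Johannsen. Both were known to simulate resolution after new variables are added to the formula. We show that for formulas of bounded width nothing has to be added. Every $k$-CNF formula with a resolution refutation of size $S$ has a regWRTI refutation, and hence a pool refutation, of size $S^{O(k^6)}$. The given refutation may have any width and any depth. In particular, both systems are polynomially equivalent to resolution on $3$-CNF formulas. We prove the same equivalence for all graph isomorphism formulas, although their width is unbounded. The proof shows that a few disjoint clauses of the formula can be used to halve the number of restarts. Repeating this leaves a number of restarts that depends only on $k$, and variable elimination removes those.
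\end{abstract}

\section{Introduction}\label{sec:intro}

One purpose of proof complexity is to determine what a search algorithm could achieve if it always made the best choices. On an unsatisfiable CNF formula, the DPLL algorithm explores a single decision tree and produces a tree-like resolution refutation. If the algorithm may also \emph{learn} clauses and \emph{restart} with an empty assignment, then it polynomially simulates general resolution~\cite{BKS,PD,AFT}. We are concerned with the model in between: clauses may be learned and reused, but the whole search has to fit into one decision tree.

This model is formalized by \emph{pool resolution}~\cite{VG} and by \emph{regular w-resolution trees with input lemmas} (regWRTI)~\cite{BHJ}. A refutation in these systems is a tree in which no variable is resolved twice on a branch, and whose leaves may reuse clauses derived further to the left. Whether they polynomially simulate resolution is a long-standing question~\cite{BHJ,BBJ,BK,BT}. Two kinds of partial answer have been published. First, a simulation is possible if one may add variables and clauses to the formula~\cite{BKS,HBPV,BHJ}. Second, several families that are hard for regular resolution~\cite{AJPU} have short pool refutations, by constructions tailored to each family~\cite{BBJ,BK}.

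Our first main result answers the question positively for every fixed clause width.

\begin{theorem}\label{thm:width}
For all $k\geq 1$ and $S\geq 2$, every $k$-CNF formula with a resolution refutation of size $S$ has a regWRTI refutation and a pool resolution refutation of size $S^{O(k^6)}$.
\end{theorem}

\noindent The formula is left unchanged, and $k$ bounds only the width of the formula, not that of the refutation. The overhead is polynomial for constant width and quasi-polynomial for polylogarithmic width.

The method also handles wide clauses, provided that the formula contains many narrow clauses that are suitably spread out. Our second main result applies this to the formula $\ISO$, which states that the graphs $\mathcal{G}$ and $\mathcal{H}$ are isomorphic and whose width can be as large as their order.

\begin{theorem}\label{thm:iso}
Let $\mathcal{G}$ and $\mathcal{H}$ be colored graphs of order $n$. If $\ISO$ has a resolution refutation of size $S$, then it has a regWRTI refutation and a pool resolution refutation of size $(S+n)^{O(1)}$.
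\end{theorem}

\noindent The exponent is an absolute constant, independent of the color class size. For arbitrary formulas we obtain a weaker bound, which is still subexponential when $S$ is polynomial in the number of variables.

\begin{corollary}\label{cor:general}
Every CNF formula in $n\geq 2$ variables with a resolution refutation of size $S\geq2$ has a regWRTI refutation and a pool resolution refutation of size $S^{O((n\log n)^{6/7})}$.
\end{corollary}

\noindent In algorithmic terms, regWRTI is equivalent to DPLL with clause learning by unit propagation and without restarts, where the algorithm is \emph{non-greedy}: it may go on branching after it has found a conflict~\cite{BHJ}. Our simulation depends on this freedom, so we make no claim about solvers that must backtrack at the first conflict. It also uses inferences whose pivot is missing from a premise. Both regWRTI and Van Gelder's system allow these, but the stricter system regRTL, which is called pool resolution in~\cite{BBJ}, does not.

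\paragraph*{Supercritical Trade-Offs and Clause Learning.}
A decision tree has depth at most the number of variables. Supercritical trade-offs, as in the work of Razborov~\cite{Razborov}, show that narrow or small refutations may have to be much deeper than this. Berkholz, Lichter, and Vinall-Smeeth~\cite{BLV} found such behavior in graph isomorphism. They construct graphs of order $n$ whose isomorphism formula is refutable in narrow width $k$, while every tree-like refutation of that narrow width has size $2^{\Omega(n^{k/2})}$. There are also $3$-CNF formulas all of whose small resolution refutations have supercritical depth~\cite{RFJNP,GMRS}.

Such refutations resolve the same variables again and again, which is just what a single decision tree forbids. For this reason Buss and Thapen~\cite{BT} proposed formulas with a supercritical trade-off as candidates for separating resolution from pool resolution. Theorems~\ref{thm:width} and~\ref{thm:iso} show that no family of bounded width and no family of isomorphism formulas gives a superpolynomial separation, however deep its small refutations have to be.

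\paragraph*{Our Techniques and Schedules.}
We first permit restarts and call the search between two of them a \emph{round}. A refutation with $S$ inferences can be carried out in $S$ rounds. Suppose that the formula contains a unit clause $z$. After $z$ has been resolved away from the other clauses, we can branch on $z$ and run one round in each branch, so the number of rounds is halved. Using a tree over spare variables in place of restarts is the idea behind the simulations in~\cite{BKS,HBPV,BHJ}, which add the spare variables to the formula.

We have to produce variables with forced values from the clauses that are already there. Take $t$ disjoint clauses of width $k$, say with positive literals only, and refute the assignments to their $N=kt$ variables in order of increasing number of ones. When an assignment $x$ is reached, all lighter assignments are refuted. Hence the zeros of $x$ force \emph{all} of its ones, and $x$ can use $2^t$ branches of a tree over the $N$ variables. Assignments of equal weight compete for the same branches. But they perform the same inferences, and we separate them by branching on variables that do not occur in the current clause. We lose a factor $N$ for the different weights and gain a factor $2^t$, which is a net gain for some $t=O(\log 2k)$. After $O(\log S)$ repetitions only $O(N^2)$ rounds are left. Clauses that contain almost all variables leave no room for the separating branches, and we treat them by a separate argument.

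\paragraph*{From Few Restarts to None.}
Below an assignment that falsifies a clause of the formula, every branch can be closed at once. We can therefore run $2^e$ rounds there, one for each assignment to $e$ further variables. The results are useful elsewhere only if they do not mention the variables we have branched on. We arrange this by eliminating $e+1$ variables in the manner of Davis and Putnam~\cite{DP}, which raises the refutation size to the power $2^{e+1}$. Since we need only $O(N^2)$ rounds, this exponent is polynomial in $k$.

\paragraph*{Further Related Work.}
Beame and Sabharwal~\cite{BS} show that solvers with backjumping and without restarts simulate resolution after a preprocessing step that adds a counter. Buss and Yolcu~\cite{BY} show that even regular resolution simulates resolution after a suitable change of the formula. In Section~\ref{sec:main} we use two familiar devices: the dichotomy between many disjoint clauses and a small hitting set (see, e.g.,~\cite{SBI}), and branching on a literal that occurs in many wide clauses~\cite{BW}.

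\section{Preliminaries}\label{sec:prelim}

\paragraph*{Formulas.}
A \emph{clause} $C$ is a set of literals without a complementary pair. Its \emph{width} is $|C|$ and its set of variables is $\var(C)$. Two clauses \emph{meet} if they share a variable, and are \emph{disjoint} otherwise. A clause \emph{misses} the variables that do not occur in it. A \emph{formula} is a set of clauses, and it is a \emph{$k$-CNF formula} if all of them have width at most $k$.

Let $\rho$ be a partial assignment. It \emph{satisfies} $C$ if it makes some literal of $C$ true, and \emph{falsifies} $C$ if it makes all of them false. If $\rho$ does not satisfy $C$, then $C|_\rho$ is obtained by deleting the false literals. The formula $F|_\rho$ consists of the clauses $C|_\rho$ for all $C\in F$ that $\rho$ does not satisfy. We write $\neg\rho$ for the clause with variable set $\dom(\rho)$ that $\rho$ falsifies. Logarithms are binary.

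A \emph{decision tree} is a binary tree in which every inner node queries a variable and has one child for each value. No variable is queried twice on a branch. The two children are ordered, and either value may come first. The \emph{trail} of a node is the partial assignment on the path to it. The \emph{size} of a tree is its number of nodes.

\paragraph*{Resolution.}
The resolution rule derives the \emph{resolvent} $A\vee B$ from $A\vee p$ and $B\vee\neg p$, and $p$ is its \emph{pivot}. A resolution refutation derives the empty clause, and its size is its number of clauses.

\begin{definition}[regWRTI~\cite{BHJ}]
A \emph{regWRTI refutation} of $F$ is a decision tree whose nodes are labeled with clauses as follows.
\begin{enumerate}
\item The root is labeled with the empty clause.
\item If a node queries $p$ and its children for $p=0$ and $p=1$ are labeled $C_0$ and $C_1$, then the node is labeled $(C_0\setminus\{p\})\cup(C_1\setminus\{\neg p\})$. The inference is \emph{proper} if $p\in C_0$ and $\neg p\in C_1$.
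\item Every leaf is labeled with a clause of $F$ or with the clause of an input-derived node that precedes it in post-order. A node is \emph{input-derived} if every inference in its subtree is proper and has a leaf as a premise.
\end{enumerate}
\end{definition}

\noindent If all earlier nodes may be reused, one obtains the system regWRTL. Every regWRTL refutation can be turned into a pool resolution refutation that is no larger~\cite[Section~1]{BK}. So it suffices to construct regWRTI refutations. Conversely, resolution polynomially simulates all three systems~\cite{BHJ,BK}.

\paragraph*{Graph Isomorphism.}
Let $\mathcal{G}$ and $\mathcal{H}$ be colored graphs of order $n$. The formula $\ISO$ of~\cite{TW,BLV} has a variable $x_{u,v}$ for each vertex $u$ of $\mathcal{G}$ and each vertex $v$ of $\mathcal{H}$. For each vertex, a positive clause of width at most $n$ says that it is matched to a vertex of the same color. The bijection clauses $\neg x_{u,v}\vee\neg x_{u,v'}$ for $v\neq v'$ and $\neg x_{u,v}\vee\neg x_{u',v}$ for $u\neq u'$ say that no vertex is matched twice. Further clauses of width two say that edges and non-edges are preserved. There are $O(n^4)$ clauses in total.

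\section{Search Trees and Schedules for Resolution with Lemmas}\label{sec:schedules}

In this section we set up a language for building regWRTI refutations. The three lemmas are routine, and their full proofs are in Appendix~\ref{a:schedules}.

\paragraph*{Steps.}
A \emph{step} is a pair $(D,p)$ of a clause $D$ and a variable $p\notin\var(D)$, its pivot. Fix a formula $F$ and a sequence of steps. At a given point of the sequence, a clause is \emph{known} if it contains a clause of $F$ or the clause of an earlier step. The step $(D,p)$ is \emph{valid} if $D\vee p$ and $D\vee\neg p$ are known when it is reached. A \emph{derivation} from $F$ is a sequence of valid steps. It \emph{refutes} $F$ if the empty clause is known at the end. A resolution refutation of size $S$ gives such a derivation with at most $S$ steps.

A formula over a variable set $V$ is \emph{$S$-bounded} if it has at most $S$ clauses, $|V|\leq S$, and it is refuted by a derivation over $V$ with at most $S$ steps. We always assume $S\geq2$.

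Let $\Pi$ be a sequence of steps, $\rho$ a partial assignment, and $K$ a clause with $\var(K)\subseteq\dom(\rho)$. We define $\Pi[\rho,K]$ by deleting each step $(D,p)$ for which $\rho$ satisfies $D$ or assigns $p$, and replacing every other step by $(D|_\rho\vee K,\,p)$.

\begin{lemma}\label{lem:transfer}
Let $\Pi$ be a derivation from $G$. Suppose that the steps of $\Pi[\rho,K]$ occur in their order within a sequence of steps from some formula, and that $C\vee K$ is known beforehand for every $C\in G|_\rho$. Then these steps are valid. Moreover, if a clause $E$ is known at some point of $\Pi$ and $\rho$ does not satisfy it, then $E|_\rho\vee K$ is known at the corresponding point. In particular, if $\Pi$ refutes $G$, then $K$ becomes known.
\end{lemma}

\noindent Taking $K$ empty shows that restrictions of $S$-bounded formulas are $S$-bounded.

\paragraph*{Search Trees.}
A \emph{search tree} is a decision tree in which each leaf is either \emph{idle} or carries one step $(D,p)$. In the second case the trail of the leaf must falsify $D$ and leave $p$ unassigned. We read the leaves from left to right. The tree is \emph{closed} for $F$ if its steps form a derivation from $F$ and the trail of every idle leaf falsifies a clause that is known when the leaf is reached.

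\begin{lemma}\label{lem:closed}
If $F$ has a closed search tree of size $s$, then it has a regWRTI refutation of size at most $3s$.
\end{lemma}

\begin{proof}[Proof Sketch]
Each step becomes at most one proper inference from two leaves, so its result is input-derived and can be reused. The remaining labels are determined by the leaves.
\end{proof}

\paragraph*{Rounds and Their Load.}
Fix a variable set $V$. It is convenient to put many steps on one leaf at first, and to separate them at the very end.

\begin{definition}[Schedule]
A \emph{layer} is a possibly empty multiset of steps with a common pivot. A \emph{round} is a decision tree with a layer at each leaf, such that the trail of the leaf neither assigns the pivot nor satisfies a clause of the layer. A \emph{schedule} for $G$ is a sequence of rounds such that, when the layers are read round by round and from left to right, every step is already valid at the beginning of its layer. It \emph{refutes} $G$ if the empty clause is known at the end.
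\end{definition}

\noindent A \emph{plain} round is one whose tree is a single leaf. Rounds need not be closed, so passing from one round to the next amounts to a restart.

The next quantity measures how crowded a round is. Let $L$ be the layer at a leaf with trail $\tau$. The \emph{weight} of a step $(D,p)\in L$ is
\[
2^{-|V\setminus(\var(D)\cup\dom(\tau))|}.
\]
A total assignment $\gamma\in\{0,1\}^V$ leads to one leaf of the round. The \emph{load at $\gamma$} is the total weight of the steps at this leaf whose clause $\gamma$ falsifies. The \emph{load} of a round or schedule is the maximum over all $\gamma$ and all rounds. Likewise, the load of a formula $G$ is the maximum over $\gamma$ of $\sum 2^{-|V\setminus\var(C)|}$, where the sum is over all $C\in G$ that $\gamma$ falsifies.

\begin{lemma}\label{lem:realize}
For every round with $s$ steps and load at most $1/2$, there is a search tree over $V$ of size at most $2|V|s+1$ that carries exactly these steps, with the layers in their original order.
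\end{lemma}

\begin{proof}[Proof Sketch]
By Hall's theorem, the steps of a layer can be given distinct assignments to all variables but the pivot, each extending the trail and falsifying the clause of its step. We extend the tree to reach these assignments.
\end{proof}

\section{Disjoint Clauses and Halving the Number of Rounds}\label{sec:halving}

We now prove the central lemma. It reduces the number of rounds at the price of more steps and a larger load.

\begin{lemma}\label{lem:halving}
Let $G$ be a formula over $V$ that contains pairwise disjoint clauses $A_1,\dots,A_t$ of width $k$, and let $X$ be the set of their $N=kt$ variables. Let $\Sigma$ be a schedule that refutes $G$, has $T$ rounds and $s$ steps, and queries no variable of $X$. Assume that $\Sigma$ and $G$ have load at most $\lambda$. Then $G$ is refuted by a schedule with
\begin{enumerate}
\item at most $N\bigl(N+\lceil T/2^t\rceil\bigr)$ rounds,
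\item at most $2^N(s+N|G|)$ steps, and
\item load at most $4^N\lambda$.
\end{enumerate}
It queries only variables that are in $X$ or are queried by $\Sigma$.
\end{lemma}

\begin{proof}
After renaming literals, all $A_j$ are positive. We call the sets $\var(A_j)$ \emph{blocks} and list $X=\{z_1,\dots,z_N\}$ block by block. For $x\in\{0,1\}^X$ let
\[
K_x:=\bigvee_{x(z)=0}z .
\]
Call $x$ a \emph{state} if it has a one in every block. If $x$ is not a state, then $K_x$ contains some $A_j$ and is known from the start.

The new schedule has a stage for each $a=t,\dots,N$. We maintain that after stage $a$, the clause $K_x$ is known for all $x$ with at most $a$ ones. For the all-ones assignment $K_x$ is empty, so the schedule refutes $G$.

Fix $a$, and call the states with exactly $a$ ones \emph{current}. If $x$ is current and $x(z)=1$, then $K_x\vee z=K_{x'}$ for an assignment $x'$ with $a-1$ ones. Thus at the beginning of the stage,
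\begin{equation}\label{eq:forced}
K_x\vee z\text{ is known for every current $x$ and every $z$ with }x(z)=1.
\end{equation}

\medskip\noindent\emph{Removing the ones.}
For a current $x$, a clause $C\in G$ that $x$ does not satisfy, and $0\leq i\leq N$, put
\[
C_{x,i}:=C|_x\;\vee\;K_x\;\vee\bigvee_{h>i,\;x(z_h)=1}\neg z_h .
\]
The clause $C_{x,0}$ contains $C$ and is therefore known. The stage begins with $N$ plain rounds. The $i$-th consists of the steps $(C_{x,i},z_i)$ for all such $x$ and $C$ with $x(z_i)=1$.

By induction on $i$, all $C_{x,i}$ are known after the $i$-th round. Indeed, if $x(z_i)=0$, then $C_{x,i}=C_{x,i-1}$. Otherwise $C_{x,i}\vee\neg z_i=C_{x,i-1}$ is known, and $C_{x,i}\vee z_i$ is known by~\eqref{eq:forced}, so the step is valid. After these rounds, $C_{x,N}=C|_x\vee K_x$ is known for all such $x$ and $C$.

\medskip\noindent\emph{Running $\Sigma$ for all current states.}
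Number the rounds of $\Sigma$ from $0$, and pad $\Sigma$ with empty rounds to a multiple of $2^t$. For $y\in\{0,1\}^X$ let $\iota(y)\in\{0,\dots,2^t-1\}$ be the number whose $j$-th most significant bit says whether $y$ has a one in the $j$-th block. We say that $y$ \emph{serves} a state $x$ if, on each block, $y$ is either all zero or equal to $x$.

The stage continues with one round for each $i=0,\dots,\lceil T/2^t\rceil-1$. This round queries $z_1,\dots,z_N$ in order, with the value $0$ first. Below the assignment $y$ it continues with the tree of round $i2^t+\iota(y)$ of $\Sigma$. Each layer $L$ of that tree is replaced by the multiset union
\[
\bigcup_{x\text{ current},\ y\text{ serves }x}L[x,K_x].
\]

This is a round. No variable is queried twice, because $\Sigma$ does not query $X$. The steps in the union have the pivot of $L$, and the union is empty if this pivot lies in $X$. If $y$ serves $x$, then every zero of $x$ is a zero of $y$, so $y$ falsifies $K_x$. Hence the trail satisfies none of the new clauses.

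Now fix a current $x$. It is nonzero on every block, so for each value of $\iota$ exactly one $y$ serves it. From left to right, these $2^t$ assignments appear in increasing order of $\iota(y)$. Consequently the layers of $\Sigma[x,K_x]$ all occur, in their original order. By Lemma~\ref{lem:transfer}, each of their steps is valid at the beginning of its layer, and $K_x$ becomes known. This completes the stage.

\medskip\noindent\emph{Bounds.}
There are at most $N$ stages, each with $N+\lceil T/2^t\rceil$ rounds. Each of the at most $2^N$ states contributes at most $N|G|+s$ steps.

For the load, fix a new round, a total assignment $\gamma$, and a current $x$. Let $\gamma_x$ be $\gamma$ with its values on $X$ replaced by $x$. Every step for $x$ comes from a clause $D$ that $x$ does not satisfy, where $D$ belongs to $G$ or to a layer of $\Sigma$. If $\gamma$ falsifies the new clause, then $\gamma_x$ falsifies $D$. The assignments $\gamma$ and $\gamma_x$ lead to the same leaf in every round of $\Sigma$. Outside $X$, the variables of the clause and of the trail have not changed, so the weight has grown by a factor of at most $2^N$. Thus $x$ contributes at most $2^N\lambda$ to the load at $\gamma$. Summing over $x$ gives $4^N\lambda$.
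\end{proof}

\section{Compressing a Refutation into Few Rounds}\label{sec:compress}

Fix $k\geq1$. From now on, $t$ is the least positive integer with $2^t\geq 2kt$, and $N:=kt=O(k\log 2k)$. With this choice Lemma~\ref{lem:halving} turns $T$ rounds into at most $T/2+N^2+N$ rounds.

To apply the lemma logarithmically often, we need a very small initial load. This is no problem for steps whose clause misses many variables. The other clauses are falsified by few assignments, so we can derive them by exhaustive case distinction. The first $i$ levels of that case distinction only bring the load down to $2^{-i}$. We therefore interleave these levels with the applications of Lemma~\ref{lem:halving}.

\begin{theorem}\label{thm:rounds}
Let $G$ be an $S$-bounded formula over $V$, and put
\[
J:=\lceil\log S\rceil+1,\qquad f:=(2N+1)J+1 .
\]
Suppose that $G$ contains $tJ$ pairwise disjoint clauses of width $k$, and that every clause of $G$ misses at least $f$ variables of $V$. Then $G$ is refuted by a schedule with at most $11N^2$ rounds, load at most $1/2$, and $2^{O(NJ)}$ steps.
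\end{theorem}

\begin{proof}
Write $V=\{v_1,\dots,v_n\}$ and $P:=\{v_1,\dots,v_f\}$. Let $\Pi$ be a derivation with at most $S$ steps that refutes $G$. Call the clause of a step of $\Pi$ \emph{wide} if it misses fewer than $f$ variables. Put $i_j:=2Nj+2$ for $0\leq j\leq J$. Then $i_J\leq f$ and
\begin{equation}\label{eq:f}
S\,2^{-f}\leq 2^{-i_J}.
\end{equation}

\medskip\noindent\emph{Deriving the wide clauses.}
We define plain rounds $\cR_1,\dots,\cR_n$, where $\cR_i$ has pivot $v_i$.

Let $U$ be the set of total assignments that agree outside $P$ with an assignment falsifying some wide clause. Then $|U|\leq S4^f$, and $U$ is closed under changing values on $P$. For $0\leq i\leq f$, let $\cB_i$ be the set of clauses with variable set $\{v_{i+1},\dots,v_n\}$ that some member of $U$ falsifies. Every clause in $\cB_0$ contains a clause of $G$, because $G$ is unsatisfiable.

For $1\leq i\leq f$, the round $\cR_i$ consists of the steps $(E,v_i)$ with $E\in\cB_i$. Both premises of such a step lie in $\cB_{i-1}$. An assignment falsifies at most one clause of $\cB_i$, so $\cB_i$ and $\cR_i$ have load at most $2^{-i}$.

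For a wide clause $D$, let $D'$ be $D$ without its literals on $P$. For $f\leq i\leq n$, let $\cE_{D,i}$ be the set of clauses that contain $D'$ and have variable set $\var(D')\cup\{v_{i+1},\dots,v_n\}$. Then $\cE_{D,f}\subseteq\cB_f$ and $\cE_{D,n}=\{D'\}$. If $i>f$ and $v_i\in\var(D)$, then $\cE_{D,i}=\cE_{D,i-1}$.

For $f<i\leq n$, the round $\cR_i$ consists of the steps $(E,v_i)$ with $E\in\cE_{D,i}$, for all wide $D$ that miss $v_i$. Both premises of such a step lie in $\cE_{D,i-1}$. The clauses of $\cE_{D,i}$ miss $P$, and an assignment falsifies at most one of them. So $\cR_i$ has load at most $S2^{-f}\leq2^{-i_J}$ by~\eqref{eq:f}.

After $\cR_n$, all wide clauses are known. Each $\cR_i$ has at most $S4^f$ steps.

\medskip\noindent\emph{The induction.}
Split the $tJ$ disjoint clauses into groups $1,\dots,J$ of size $t$. Put $G_j:=G\cup\cB_{i_j}$. By~\eqref{eq:f}, the formula $G$ has load at most $2^{-i_J}$, so $G_j$ has load at most $2^{1-i_j}$. For $j=J,\dots,0$ we construct a schedule $\Sigma_j$ that refutes $G_j$, has load at most $2^{1-i_j}$, and queries only variables from the groups $j+1,\dots,J$.

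The schedule $\Sigma_J$ consists of $\cR_{i_J+1},\dots,\cR_n$, followed by one plain round for each step of $\Pi$ whose clause is not wide, in the order of $\Pi$. Each of these last rounds has load at most $2^{-f}$. So $\Sigma_J$ has the required properties and at most $2S$ rounds.

Given $\Sigma_j$ with $j\geq1$, apply Lemma~\ref{lem:halving} to $G_j$, $\Sigma_j$, and group $j$. The result refutes $G_j$ with load at most
\[
4^N\cdot2^{1-i_j}=2^{1-i_{j-1}}.
\]
To obtain $\Sigma_{j-1}$, put the $2N$ rounds $\cR_{i_{j-1}+1},\dots,\cR_{i_j}$ in front of it. They derive $\cB_{i_j}$ from $\cB_{i_{j-1}}$ and respect the bound on the load.

Finally, put $\cR_1$ and $\cR_2$ in front of $\Sigma_0$. Since $i_0=2$, this schedule refutes $G$ with load at most $1/2$.

\medskip\noindent\emph{Bounds.}
Let $T_j$ be the number of rounds of $\Sigma_j$. We have $T_J\leq2S\leq2^J$ and $T_{j-1}\leq T_j/2+N^2+3N$. So the final schedule has at most $1+2(N^2+3N)+2\leq11N^2$ rounds.

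Let $s_j$ be the number of steps of $\Sigma_j$, and put $M:=2S4^f$. Then $|G_j|\leq M$, $s_J\leq SM$, and $s_{j-1}\leq2^N(s_j+NM)+NM$. As $S\leq 2^J$ and $f=O(NJ)$, the final schedule has $2^{O(NJ)}$ steps.
\end{proof}

\section{Removing the Last Restarts}\label{sec:closing}

We next fit the remaining rounds into a single closed search tree. For a formula $G$ and a variable $y$, let $\Elim(G,y)$ consist of the clauses of $G$ that miss $y$ and all non-tautological resolvents on $y$ of two clauses of $G$. This is the elimination step of Davis and Putnam~\cite{DP}.

\begin{lemma}\label{lem:elim}
If $G$ is $S$-bounded over $V$, then $\Elim(G,y)$ is $2S^2$-bounded over $V\setminus\{y\}$.
\end{lemma}

\begin{proof}[Proof Sketch]
For each clause $E\vee\neg y$ of $G$, a refutation of $G|_{y=0}$ yields a derivation of $E$ from $\Elim(G,y)$. Afterwards we refute $G|_{y=1}$. See Appendix~\ref{a:elim} for the full proof.
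\end{proof}

\noindent The following theorem is our main technical result. It does not restrict the width of $F$.

\begin{theorem}\label{thm:scattered}
There is an absolute constant $c$ such that the following holds for all $k\geq1$. Let $F$ be $S$-bounded, and let $\cA\subseteq F$ be a family of pairwise disjoint clauses of width $k$ such that
\begin{enumerate}
\item $|\cA|\geq ck^4\log S$, and
\item every clause of $F$ meets at most $|\cA|/(ck^3)$ members of $\cA$.
\end{enumerate}
Then $F$ has a closed search tree of size $S^{O(k^5)}$.
\end{theorem}

\begin{proof}
Put $e:=\lceil\log(11N^2)\rceil$, $q:=2^{e+1}$, and $S^*:=(2S)^q$. Let $J$ and $f$ be the parameters of Theorem~\ref{thm:rounds} for $S^*$, and put $I:=(e+k)J$. We have $q=O(N^2)=O(k^3)$ and $J=O(N^2\log S)$. Both $I$ and $f$ are $O(N^3\log S)=O(k^4\log S)$. So we can fix $c$ such that
\begin{equation}\label{eq:c}
q\leq ck^3/4,\qquad I+e+1\leq|\cA|/4,\qquad f\leq|\cA|/2 .
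\end{equation}

\medskip\noindent\emph{Eliminated formulas.}
Choose $B\in\cA$, and let $Y=\{y_1,\dots,y_e\}$ contain one variable from each of $e$ further members of $\cA$. These $e+1$ members are \emph{reserved}. Define
\[
F_0:=F,\qquad F_i:=\Elim(F_{i-1},y_i)\ \ (1\leq i\leq e),\qquad F_z:=\Elim(F_e,z)\ \ (z\in\var(B)).
\]
We regard these $e+k$ eliminations, in this order, as \emph{tasks}. Each task has a pivot and a set of resolvents.

By Lemma~\ref{lem:elim}, all these formulas are $S^*$-bounded. Each of their clauses is contained in a union of at most $q$ clauses of $F$. By~\eqref{eq:c}, it therefore meets at most $|\cA|/4$ members of $\cA$.

\medskip\noindent\emph{Guards.}
For each task in turn we choose at most $J$ members of $\cA$, its \emph{guards}, so that every resolvent of the task is disjoint from at least one of them. Guards are not reserved, and no member is chosen twice.

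This can be done greedily. By~\eqref{eq:c}, at least $3|\cA|/4$ members are available at all times, and every resolvent is disjoint from at least half of the available ones. So some available member is disjoint from at least half of the resolvents not yet dealt with. There are at most $S^*<2^J$ resolvents, so $J$ guards suffice.

Call the members of $\cA$ that are neither reserved nor guards \emph{spare}. Let $V$ be the set of variables of $F$ that lie outside $Y$, $\var(B)$, and the guards. Every clause of an eliminated formula is disjoint from at least $|\cA|/2\geq f$ spare members, so
\begin{equation}\label{eq:miss}
\text{every clause of an eliminated formula misses at least $f$ variables of $V$.}
\end{equation}
The spare members belong to all eliminated formulas, and there are at least $f\geq tJ$ of them.

\medskip\noindent\emph{Learning the resolvents.}
The upper part of the search tree goes through the guards, task by task. We maintain the following invariant.
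\begin{description}
\item[(I)] At a node where all guards of a task have been processed, every clause of the formula produced by this task is known, unless the trail satisfies it.
\end{description}
Suppose that we are at a node with trail $\rho$, that the next guard is $A$, and that its task has pivot $y$. Query all variables of $A$, placing the assignment that falsifies $A$ leftmost. Below each of the other assignments, continue with the next guard.

Below the falsifying assignment we carry out the steps $(D,y)$ for all resolvents $D$ of the task that are disjoint from $A$ and not satisfied by $\rho$. Such a $D$ is the resolvent of two clauses contained in $D\vee y$ and $D\vee\neg y$. The trail $\rho$ satisfies neither of them, since it does not assign $y$. They belong to $F$ or to the formula of an earlier task, so they are known by~(I), and the step is valid.

To place these steps, consider the plain round with the steps $(D|_\rho,y)$ over the variables that are still unassigned. By~\eqref{eq:miss} its load is at most $S^*2^{-f}\leq1/2$. Attach the tree given by Lemma~\ref{lem:realize}, with $(D,y)$ in place of $(D|_\rho,y)$. The full trail of the leaf for $D$ falsifies $D$, and the trail of every idle leaf falsifies $A$.

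To verify (I), let $D$ be a resolvent of the task that the current trail does not satisfy. It is disjoint from one of the guards of the task. So it was derived below the falsifying assignment of this guard, which lies to the left of the current node. The other clauses of the formula are inherited from $F$ or from an earlier task.

\medskip\noindent\emph{Closing the branches.}
Consider a node with trail $\rho$ at which all guards have been processed. Query all variables of $B$. Order the tree so that its leaves $\beta_0,\dots,\beta_m$, where $m=2^k-1$, form a reflected Gray code starting with the assignment that falsifies $B$. Thus consecutive leaves differ in exactly one variable. Such an order is obtained by making the right subtree of each node the mirror image of its left subtree.

We proceed from left to right and ensure that, when $\beta_i$ is reached, $\rho\cup\beta_i$ falsifies a known clause. For $i=0$ this clause is $B$.

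Let $i<m$, let $z$ be the variable on which $\beta_i$ and $\beta_{i+1}$ differ, and let $\alpha$ be $\rho\cup\beta_i$ with $z$ left unassigned. The formula $G:=F_z|_\alpha$ is $S^*$-bounded over $V$. It contains the spare members and, by~\eqref{eq:miss}, satisfies the hypotheses of Theorem~\ref{thm:rounds}. Hence it is refuted by a schedule over $V$ with at most $11N^2\leq2^e$ rounds and load at most $1/2$.

Below $\beta_i$, query all variables of $Y$. Below the $h$-th of the $2^e$ resulting nodes, attach the search tree that Lemma~\ref{lem:realize} gives for the $h$-th round, if there is one. Replace every step $(D,p)$ in these trees by $(D\vee\neg\alpha,\,p)$. The trail of its leaf extends $\alpha$, so it falsifies the new clause.

By (I), the clause $C\vee\neg\alpha$ is known for every $C\in G$. By Lemma~\ref{lem:transfer}, all the new steps are valid and $\neg\alpha$ becomes known. This clause is falsified by $\rho\cup\beta_{i+1}$, as required. The trail of every idle leaf below $\beta_i$ falsifies the known clause that $\rho\cup\beta_i$ falsifies. Finally, $\beta_m$ is an idle leaf. So the whole search tree is closed.

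\medskip\noindent\emph{Size.}
The part of the tree that queries the guards, $B$, and $Y$ has $2^{O(kI)}$ nodes. Each tree attached to it has size $2^{O(NJ)}$. Since $kI=O(k^5\log S)$ and $NJ=O(k^4\log S)$, the total size is $S^{O(k^5)}$.
\end{proof}

\section{Polynomial Simulations of Resolution}\label{sec:main}

We can now derive the results stated in the introduction. By Lemma~\ref{lem:closed}, it suffices to construct closed search trees.

Closed search trees can be combined as follows. Suppose that a decision tree is given together with a closed search tree for $F|_\rho$, on the unassigned variables, for each of its leaves $\rho$. Attach these trees, adding $\neg\rho$ to the clause of each step. By Lemma~\ref{lem:transfer}, the result is closed for $F$.

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Discard all clauses that do not contribute to the empty clause in the given refutation. Every remaining variable is the pivot of some inference, so the remaining formula is $S$-bounded. We show by induction on $k$ that every $S$-bounded $k$-CNF formula $F$ has a closed search tree of size at most $S^{c'k^6}$, for a sufficiently large absolute constant $c'$.

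For $k=0$, the formula contains the empty clause and one idle leaf suffices. For $k\geq1$, let $\cA$ be a maximal family of pairwise disjoint clauses of $F$ of width exactly $k$.

Suppose that $|\cA|\geq ck^4\log S$. Every clause meets at most $k\leq|\cA|/(ck^3)$ members of $\cA$, so Theorem~\ref{thm:scattered} applies.

Otherwise, query all variables of $\cA$. There are fewer than $ck^5\log S$ of them, and by maximality every clause of width $k$ contains one. So at each leaf $\rho$, the formula $F|_\rho$ is an $S$-bounded $(k-1)$-CNF formula. The combined tree has size at most
\[
2S^{ck^5}\cdot S^{c'(k-1)^6}\leq S^{c'k^6},
\]
because $k^6-(k-1)^6\geq k^5$ and we may take $c'\geq c+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
The formula $\ISO$ is $S'$-bounded for some $S'=O(S+n^4)$. Choose $\lfloor n/2\rfloor$ disjoint pairs of vertices of $\mathcal{H}$. Let $\cA$ consist of the clauses $\neg x_{u,v}\vee\neg x_{u,v'}$, where $u$ is a vertex of $\mathcal{G}$ and $\{v,v'\}$ is one of these pairs. These are $n\lfloor n/2\rfloor$ pairwise disjoint clauses of width two.

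Suppose that $\lfloor n/2\rfloor\geq8c$ and $|\cA|\geq16c\log S'$. Every clause has width at most $n$ and so meets at most $n\leq|\cA|/(8c)$ members of $\cA$. Then Theorem~\ref{thm:scattered} applies with $k=2$.

Otherwise the number $n^2$ of variables is $O(\log S')$. Then the complete decision tree has size polynomial in $S'$, and it is closed with all leaves idle.
\end{proof}

\noindent For example, Tor\'an and W\"orz~\cite{TW} show that if a first-order sentence with $k$ variables distinguishes $\mathcal{G}$ and $\mathcal{H}$, then $\ISO$ has a refutation of narrow width $k-1$, and hence a resolution refutation of size $n^{O(k)}$. By Theorem~\ref{thm:iso}, it also has a regWRTI refutation of size $n^{O(k)}$. This covers the graphs of~\cite{BLV}.

\begin{proof}[Proof of Corollary~\ref{cor:general}]
As before, we may assume that the formula is $S$-bounded. Put $k:=\lceil(n\log n)^{1/7}\rceil$. As long as the restricted formula has clauses of width greater than $k$, branch on a literal that occurs in as many of them as possible. It occurs in at least a $k/(2n)$ fraction of them.

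On each branch, the chosen literal is therefore made true at most $b=O((n/k)\log S)$ times. Branches have length at most $n$, so there are at most $(n+1)^b$ leaves. At each leaf, use the closed search tree from the proof of Theorem~\ref{thm:width}. The total size is
\[
S^{O((n/k)\log n+k^6)}=S^{O((n\log n)^{6/7})}.\qedhere
\]
\end{proof}

\noindent The constructions involve only greedy choices and bipartite matchings, and can be carried out in time polynomial in the stated size bounds and the size of the input. So on $k$-CNF formulas for each fixed $k$, and on graph isomorphism formulas, the systems regWRTI, regWRTL, pool resolution, and resolution are all p-equivalent.

\paragraph*{Conclusion and Open Questions.}
We showed that one decision tree with learned clauses is as strong as general resolution, up to a polynomial, for formulas of bounded width and for graph isomorphism. The simulation does nearly all of its work below assignments that already falsify a known clause. It would be interesting to know whether a greedy algorithm, which has to backtrack from such an assignment, can achieve the same on $3$-CNF formulas. A second question is whether the improper inferences can be avoided, that is, whether Theorem~\ref{thm:width} holds for regRTL. Finally, we have not optimized the exponent $O(k^6)$, and we ask for its true dependence on $k$.

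\appendix

\section{Proofs from Section~\ref{sec:schedules}}\label{a:schedules}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
We prove the claim about known clauses by induction along $\Pi$. If $E$ contains $D$ and $\rho$ does not satisfy $E$, then $\rho$ does not satisfy $D$, and $E|_\rho$ contains $D|_\rho$. So it suffices to consider the clauses of $G$ and the clauses of steps. For the clauses of $G$, the claim is the hypothesis.

Let $(D,p)$ be a step such that $\rho$ does not satisfy $D$. Suppose first that $\rho$ assigns $p$. Then one of the premises $D\vee p$ and $D\vee\neg p$ is not satisfied and restricts to $D|_\rho$. By induction, $D|_\rho\vee K$ is already known.

If $\rho$ does not assign $p$, then by induction $D|_\rho\vee K\vee p$ and $D|_\rho\vee K\vee\neg p$ are known. So the step $(D|_\rho\vee K,\,p)$ is valid, and its clause is known afterwards.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closed}]
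We process the leaves from left to right. Call a clause \emph{usable} if it belongs to $F$ or labels an input-derived node constructed so far. We maintain that every known clause contains a usable one.

The trail of an idle leaf falsifies a known clause. Label the leaf with a usable clause contained in it.

For a leaf with step $(D,p)$, choose usable clauses $C_0\subseteq D\vee p$ and $C_1\subseteq D\vee\neg p$. If one of them is contained in $D$, label the leaf with that clause. Otherwise $p\in C_0$ and $\neg p\in C_1$. In this case let the leaf query $p$, which its trail does not assign, and give it two children labeled $C_0$ and $C_1$. This is a proper inference from two leaves. Its result is input-derived and contained in $D$. In both cases $D$ now contains a usable clause.

Label the remaining nodes by the inference rule. Every leaf label is falsified by its trail, and the rule preserves this property. The root has the empty trail, so its label is the empty clause. We have added at most two nodes per leaf.
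\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:realize}]
Consider a leaf with trail $\tau$ and a nonempty layer $L$ with pivot $p$. Put $W:=V\setminus(\dom(\tau)\cup\{p\})$. Let each step $(D,p)\in L$ spread one unit of mass uniformly over the assignments in $\{0,1\}^W$ that falsify $D|_\tau$. Each of these assignments receives twice the weight of the step. Since the load is at most $1/2$, every assignment receives total mass at most $1$.

It follows that any $j$ steps of $L$ together put mass on at least $j$ assignments. By Hall's theorem, we can choose distinct assignments in $\{0,1\}^W$, one for each step, that falsify the respective clauses $D|_\tau$. Below the leaf, query all variables of $W$ and put each step on the leaf of its assignment.

Do this for all leaves of the round, and then replace every maximal subtree without steps by an idle leaf. Each remaining inner node lies on the path to one of the $s$ steps. So there are at most $|V|s$ inner nodes and at most $2|V|s+1$ nodes in total.
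\end{proof}

\section{Proof of Lemma~\ref{lem:elim}}\label{a:elim}

\begin{proof}
The formula $\Elim(G,y)$ has at most $S+S^2\leq2S^2$ clauses. Let $\Pi$ be a derivation with at most $S$ steps that refutes $G$.

Consider a clause $E\vee\neg y\in G$, where $E$ misses $y$. Let $\rho$ be the assignment that falsifies $E$ and sets $y=0$. Let $C\in G$ be a clause that $\rho$ does not satisfy. Then $C$ contains neither $\neg y$ nor the negation of a literal of $E$, and
\[
C|_\rho\vee E=(C\setminus\{y\})\vee E .
\]
If $C$ misses $y$, this clause contains $C$. Otherwise it is the resolvent of $C$ and $E\vee\neg y$. In both cases it contains a clause of $\Elim(G,y)$. By Lemma~\ref{lem:transfer}, the steps of $\Pi[\rho,E]$ form a derivation from $\Elim(G,y)$ after which $E$ is known.

Carry this out for each of the at most $S$ clauses $E\vee\neg y$. Then all clauses of $G|_{y=1}$ are known. A last application of Lemma~\ref{lem:transfer}, with the assignment $y=1$ and the empty clause $K$, gives the empty clause. We have used at most $S^2+S\leq2S^2$ steps, none of which mentions $y$.
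\end{proof}

\end{document}
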